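\documentclass[12pt]{amsart}

\usepackage{amsmath,amsfonts,amssymb}
\usepackage[colorlinks,citecolor=red,linkcolor=blue]{hyperref}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\sS}{\mathsf{S}}
\newcommand{\ol}{\overline}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\reg}{reg}
\DeclareMathOperator{\gap}{gap}
\DeclareMathOperator{\Hess}{Hess}

\begin{document}

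\title[Division with loss and essential normality]{Division with loss and essential normality: an effective Arveson--Douglas theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M\subseteq\bC[z_1,\ldots,z_d]^r$ be a submodule generated by homogeneous polynomials of degree at most $m$, and let $S_1,\ldots,S_d$ be the compression of the $d$-shift to its orthogonal complement. We prove that in degree $n$ the commutators $[S_i^*,S_j]$ have norm at most
\[
\frac{(2mr)^{e_d}}{n+1},\qquad e_d=(2d)^{Cd},
\]
where $C$ is absolute. Thus the constant in the recently proved Arveson--Douglas conjecture is bounded independently of the coefficients of the generators, and polynomially in their degree and in the multiplicity. A doubly exponential dependence on $d$ is unavoidable, even for ideals generated by quadrics. We first show that a division property with polynomial loss implies essential normality, with a constant that is polynomial in the \emph{exponent} of the loss. We then show that every submodule has this property, with an explicit exponent.
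\end{abstract}

\maketitle

\section{Introduction and preliminaries}

\subsection{The basic setting}

Write $\bC[z]=\bC[z_1,\ldots,z_d]$, and let $M$ be a submodule of $\bC[z]^r$. Suppose that $\cH$ is a Hilbert space completion of $\bC[z]$ on which the coordinate functions are bounded multipliers. Let $\cQ$ be the orthogonal complement of $M$ in $\cH\otimes\bC^r$, and let $S_j$ be the compression to $\cQ$ of multiplication by $z_j$. The quotient module $\cQ$ is \emph{$p$-essentially normal} if every $[S_i^*,S_j]$ lies in the Schatten $p$-class. If $M$ is generated by homogeneous polynomials we call it \emph{homogeneous}, and we write $M_n$ and $\cQ_n$ for the parts of degree $n$.

All constants hidden in the notation $O(\cdot)$ are absolute. In particular they do not depend on $d$.

\subsection{The Fock space}

The Fock space $\cF$ consists of the entire functions that are square integrable for $d\gamma=\pi^{-d}e^{-|z|^2}dV$. Monomials are orthogonal and $\|z^\alpha\|^2=\alpha!$. Norms and distances of (vector valued) functions refer to $\cF$ unless stated otherwise. The main quantity in this paper is
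\[
\kappa(M)=\sup\Big\{\sum_{j=1}^d\dist(\partial_jf,M)^2 : f\in M,\ \|f\|\le1\Big\}.
\]

We write $f_j$ for the homogeneous part of degree $j$ of a holomorphic function $f$, and $T_nf=f_0+\cdots+f_n$. We also put $f^\sharp(z)=|f(z)|e^{-|z|^2/2}$, so that $f^\sharp\le\|f\|$. For $p\in\bC^d$ the operator
\[
(W_pf)(z)=f(z+p)e^{-\la z,p\ra-|p|^2/2}
\]
is unitary, $W_p^*=W_{-p}$, and $(W_pf)^\sharp(z)=f^\sharp(z+p)$. Expanding the exponential shows that $W_p$ maps the closure of $M$ onto the closure of the translate $M^p=\{f(\cdot+p):f\in M\}$. A few elementary estimates in $\cF$ are collected in Lemma \ref{lem:fock} in the appendix.

\subsection{Division with loss}

A polynomial matrix $A$ has \emph{size at most $K$} if it has at most $K$ rows and at most $K$ columns, and
\[
\|A(z)\|\le e^K(1+|z|)^K\qquad(z\in\bC^d).
\]
In particular $\deg A\le K$. The letter $K$ always denotes an integer.

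\begin{definition}\label{def:loss}
A submodule $M$ has \emph{division with loss $K$ at the origin} if there is a matrix $A$ of size at most $K$, with columns in $M$, such that for every $f\in M$ and every $n\ge K$ there is a vector polynomial $g$ with
\[
\deg g\le n,\qquad T_n(Ag)=T_nf,\qquad \|g\|\le n^K\|f\|.
\]
It has \emph{division with loss $K$} if every translate $M^p$ has division with loss $K$ at the origin.
\end{definition}

The stable division property of \cite{Sha11,BiSh} asks for representations $f=\sum g_iq_i$ in which $\sum\|g_iq_i\|$ is at most a constant times $\|f\|$. Definition \ref{def:loss} tolerates a large power of the degree.

\subsection{The Hilbert spaces $\cH_d^{(t)}$}

For $t\ge-d$ let $\cH_d^{(t)}$ be the space on the unit ball with reproducing kernel $(1-\la z,w\ra)^{-(d+t+1)}$. The values $t=-d,-1,0$ give the Drury--Arveson space $H^2_d$, the Hardy space and the Bergman space. In degree $n$ the inner product of $\cH_d^{(t)}$ is that of $\cF$ divided by $\prod_{i=1}^n(d+t+i)$. The following reduction is well known (see \cite{Sha11,Esc11} and \cite[Section 2]{BD}).

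\begin{lemma}\label{lem:reduction}
If $M$ is homogeneous then, in every $\cH_d^{(t)}$,
\[
\big\|[S_i^*,S_j]|_{\cQ_n}\big\|\le\frac{1+\kappa(M)}{n+1}.
\]
In $H^2_d$ one also has $\sup_{j,n}(n+1)\|[S_j^*,S_j]|_{\cQ_n}\|\ge\kappa(M)/d-1$.
\end{lemma}

\begin{proof}
Put $b=n+1+d+t$. On $\cQ_{n+1}$ we have $S_j^*=\partial_j/b$. Let $B_j:\cQ_n\to M_{n+1}$ be multiplication by $z_j$ followed by orthogonal projection. Its Fock adjoint is $B_j^*=P_{\cQ_n}\partial_j$, so $\kappa(M)=\sup_n\|\sum_jB_jB_j^*\|$. The product rule gives
\[
b\,[S_i^*,S_j]=(\delta_{ij}-S_jS_i^*)-B_i^*B_j\quad\text{on }\cQ_n .
\]
The term in parentheses has norm at most $1$, and both assertions follow.
\end{proof}

\subsection{What this paper is about}

The Arveson--Douglas conjecture \cite{Arv02,Dou06} asserts that the quotient of $H^2_d\otimes\bC^r$ by a homogeneous submodule is $p$-essentially normal whenever $p$ exceeds the dimension of its support. It was first verified in special cases, among them monomial submodules \cite{Arv05,Dou06}, principal ideals \cite{GW08} and varieties that are smooth away from the origin \cite{EE15}. Shalit \cite{Sha11} proved that it follows from stable division. Biswas and Shalit \cite{BiSh} extended this implication to non-homogeneous ideals, and Y.~Wang \cite{Wan19} developed a local version of it.

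The conjecture has now been proved by Bruce and Dor-On \cite{BD} and, independently, by Ding, Fang and Tang \cite{DFT1}, who also treated non-homogeneous submodules \cite{DFT2}. In our notation, \cite{BD} and \cite{DFT1} show that $\kappa(M)<\infty$ for each homogeneous $M$. Both proofs obtain the constant by compactness, and neither estimates it. They therefore do not say from which degree on the relations defining $M$ act almost normally, or which features of $M$ govern this.

We answer this question. Theorem \ref{thm:main} states that if $M\subseteq\bC[z]^r$ is generated in degrees at most $m$, then
\begin{equation}\label{eq:intro}
\kappa(M)\le(2mr)^{(2d)^{Cd}},
\end{equation}
with $C$ absolute. The bound does not involve the coefficients, the number of generators or the singularities. For fixed $d$ it is polynomial in $m$ and $r$, so the commutators in degree $n$ are small even for modules whose generators have degree a small power of $n$.

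The shape of \eqref{eq:intro} is correct. For large $d$ there are homogeneous ideals generated in degrees at most $m$ with $\kappa\ge m^{2^{c_0d}}$, where $c_0>0$ is absolute (Proposition \ref{prop:lower}), and the dependence on $r$ cannot be dropped (Example \ref{ex:rank}). We also obtain an effective decay estimate for the reproducing kernel of $M$, and an extension of Bombieri's inequality from principal ideals to all homogeneous submodules (Corollary \ref{cor:bombieri}). The estimate \eqref{eq:intro} holds for non-homogeneous $M$ too, but we deduce consequences on the ball only in the homogeneous case.

As in \cite{BiSh}, the proof has two halves: a division property implies essential normality, and the modules in question have that property. Theorem \ref{thm:loss_EN} shows that division with loss $K$ bounds $\kappa(M)$ by a power of $K$. The main point is that the exponent of the loss appears, and not the loss itself. This is what allows the crude division estimates of Theorem \ref{thm:division} to give a polynomial bound.

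We use no result of \cite{BD,DFT1,DFT2}, but two of our steps have antecedents there. Bruce and Dor-On argue by induction on $d$, restricting a limit ideal to the hyperplane orthogonal to a direction in which it is translation invariant. Section \ref{sec:EN} is a quantitative induction of this kind. In place of limits, we use a Monge--Amp\`ere mass bound to count the places where no direction of approximate invariance exists. Ding, Fang and Tang obtain division in compact families by perturbing a standard basis in a weighted coefficient norm and counting dimensions. Lemma \ref{lem:monomial}(1) is this argument; division in $\ell^1$ norms appears already in \cite{Sha11}. Non-effective division with polynomial loss is classical \cite[Chapter VII]{Hor}.

\section{Division with loss and essential normality}\label{sec:EN}

Let $c\ge100$ be an absolute integer, to be fixed at the end of the proof of Proposition \ref{prop:graph}, and put
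\[
a_d=c^d(d!)^3,\qquad K_d=a_d^3 .
\]
For $d\ge1$ and $K\ge K_d$ we have
\begin{equation}\label{eq:large}
K\ge(100d)^d,\qquad 20\,a_d\log K\le K .
\end{equation}
These inequalities absorb all constants that depend only on $d$.

We begin with graphs. For a polynomial matrix $A$ with $s$ columns put
\[
\Gamma_A=\{(Ag,g):g\in\bC[z]^s\},\qquad \Gamma_A(n)=\{(Ag,g):\deg g\le n\}.
\]
Write $A^p=A(\cdot+p)$, so that $(\Gamma_A)^p=\Gamma_{A^p}$.

\begin{proposition}\label{prop:graph}
Let $A$ have size at most $K$, where $K\ge K_d$, and let $n=K^{a_d}$. Let $P$ and $P_n$ be the orthogonal projections onto $\ol{\Gamma_A}$ and $\Gamma_A(n)$. Then $\|(P-P_n)\xi\|\le e^{-K}$ for every constant unit vector $\xi$.
\end{proposition}

The proof is by induction on $d$, the case $d=0$ being trivial. Assume the proposition in dimension $d-1$, and fix $A$, $K$ and $n$ as above. By \eqref{eq:large},
\begin{equation}\label{eq:size}
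A^p\text{ has size at most }K^2\text{ whenever }|p|\le n .
\end{equation}
We use the parameters
\[
k=K^{2a_{d-1}},\quad N=Kk,\quad L=N^2,\quad \eps=N^{-3d},\quad \eta=\eps N^{-3},\quad \lambda=\eta^{2d+1}.
\]
Note that $N\ge K^3$.

Let $v$ be a unit vector, and let $\mathcal P_v$ be the space of vector polynomials of degree at most $N$ on the hyperplane $v^\perp$, with the Fock norm of $v^\perp$. For $p\in\bC^d$ define the \emph{slice}
\[
E_v(p)=\Gamma_{A^p|_{v^\perp}}(k)\subseteq\mathcal P_v .
\]
Its dimension is independent of $p$ and is at most $N^d$. Let $\Psi_v(p)$ be the exterior product of the vectors $(A^pg,g)\in\mathcal P_v$, as $g$ runs over a fixed basis of the vector polynomials of degree at most $k$ on $v^\perp$. Then $\Psi_v$ is a nowhere vanishing polynomial map of degree at most $N^{d+1}$. Hence $u_v=\log|\Psi_v|^2$ is smooth and plurisubharmonic.

Fix an $\eta$-net $\mathcal V$ of the unit sphere with at most $(3/\eta)^{2d}$ elements, and put $u=\sum_{v\in\mathcal V}u_v$. Write $\Hess u=(\partial_i\ol\partial_ju)$. We call $p$ \emph{good} if the positive semidefinite matrix
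\[
\int_{B(p,L)}\Hess u\,dV
\]
has an eigenvalue at most $\lambda$, and \emph{bad} otherwise.

\begin{lemma}\label{lem:count}
The bad points can be covered by $J\le N^{O(d^3)}$ balls of radius $2L$.
\end{lemma}

\begin{proof}
Let $0\le\chi\le1$ be smooth, equal to $1$ on $B(0,2L)$ and supported in $B(0,3L)$. The function $U=u*\chi$ is smooth and plurisubharmonic, and $U\le D\log(1+|z|)+\mathrm{const}$ with
\[
D=2N^{d+1}|\mathcal V|\int\chi\,dV\le N^{O(d^2)}.
\]
If $p$ is bad, then $\Hess U\ge\lambda I$ on all of $B(p,L)$. This ball therefore contributes at least $\lambda^d$ to $\int\det\Hess U\,dV$. By Lemma \ref{lem:MA}, a $2L$-separated set of bad points has at most $(2(D+1)/\lambda)^d\le N^{O(d^3)}$ elements. Take a maximal such set.
\end{proof}

At a good point, the elements of a suitable slice extend to elements of the graph that are almost constant in the normal direction. We regard a function on $v^\perp$ as a function on $\bC^d$ that is constant along $v$. This preserves Fock norms.

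\begin{lemma}\label{lem:lift}
Let $p$ be good and $|p|\le n$. There is $v\in\mathcal V$ such that for every $q\in E_v(p)$ with $\|q\|\le1$ there is $h\in\Gamma_{A^p}(2N)$ with $\|h-q\|\le\eps$.
\end{lemma}

\begin{proof}
For subspaces of the same finite dimension put $\gap(E,E')=\|P_E-P_{E'}\|$. This is the largest distance from a unit vector of $E$ to $E'$.

Let $w$ be a unit direction in which the integral over $B(p,L)$ of the Levi form of $u$ is at most $\lambda$. Choose $v\in\mathcal V$ with $|v-w|\le\eta$, and put $w'=w/\la w,v\ra$. Then $w'=v+y_1$ with $y_1\perp v$ and $|y_1|\le2\eta$. The points $p+y+tw'$, where $y\perp v$, $|y|\le\eta$ and $|t|\le L/2$, lie in $B(p,L)$. Every summand of $u$ is plurisubharmonic, so by Fubini's theorem there is such a $y=y_0$ with
\[
\int_{|t|<L/2}\partial_t\ol\partial_t\,u_v(p+y_0+tw')\,dA(t)\le2(d-1)!\,\lambda\eta^{-2d+2}\le\eta^2 .
\]
By Lemma \ref{lem:area},
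\[
\gap\big(E_v(p+y_0+tw'),E_v(p+y_0)\big)\le10\eta\qquad(|t|\le L/4).
\]
For $y\perp v$ and any $p'$, the slice $E_v(p'+y)$ is the image of $E_v(p')$ under translation by $y$. On $\mathcal P_v$ the derivative in a unit direction has norm at most $\sqrt N$, so this translation differs from the identity by at most $e^{|y|\sqrt N}-1$. We apply this to $y_0$ and to $y_0+ty_1$, both of length at most $L\eta$, and obtain
\[
\gap\big(E_v(p+tv),E_v(p)\big)\le10\eta+4N^{5/2}\eta\le\eps/10\qquad(|t|\le L/4).
\]

Consequently there is a unique $q_t\in E_v(p+tv)$ whose orthogonal projection onto $E_v(p)$ is $q$. It depends holomorphically on $t$, and $\|q_t-q\|\le\eps/5$. Write
\[
q_t(y)=\big(A^p(tv+y)g_t(y),\,g_t(y)\big),\qquad q_t=\sum_jt^jq^{(j)},\qquad g_t=\sum_jt^jg^{(j)} .
\]
Then $q^{(0)}=q$, and Cauchy's estimate gives $\|g^{(j)}\|\le\|q^{(j)}\|\le(\eps/5)(4/L)^j$ for $j\ge1$. Define
\[
g(tv+y)=\sum_{j\le N}t^jg^{(j)}(y),\qquad h=(A^pg,g)\in\Gamma_{A^p}(2N).
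\]
The part of $h-q$ of degree at most $N$ in $t$ is $\sum_{j=1}^Nt^jq^{(j)}$. Its squared norm is $\sum_{j=1}^Nj!\,\|q^{(j)}\|^2\le(\eps/5)^2$.

Since $\deg A\le K$, the rest of $h-q$ is an orthogonal projection of $(A^pg',0)$, where $g'=\sum_{N-K<j\le N}t^jg^{(j)}$. We have
\[
\|g'\|^2\le\sum_{N/2<j\le N}(16N/L^2)^j\le N^{-N}.
\]
By \eqref{eq:size} and Lemma \ref{lem:fock}(3), $\|A^pg'\|\le(2N)^{K^2}N^{-N/2}\le\eps/2$.
\end{proof}

\begin{lemma}\label{lem:mean}
Let $p$ be good, $|p|\le n$, and let $f\in\ol{\Gamma_A}$ with $\|f\|\le1$. There is $h\in\Gamma_{A^p}(2N)$ with $\|h\|\le2$ such that
\[
f^\sharp(p)\le|\la W_pf,h\ra|+\tfrac12\sup_{B(p,L)}f^\sharp+e^{-K^2}.
\]
\end{lemma}

\begin{proof}
Put $F=W_pf$, and choose a unit vector $\zeta$ with $\la F(0),\zeta\ra=|F(0)|=f^\sharp(p)$. Take $v$ from Lemma \ref{lem:lift}, and let $q$ be the projection of the constant function $\zeta$ onto $E_v(p)$.

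The restriction $F|_{v^\perp}$ has norm at most $1$ and lies in the closure of the graph of $A^p|_{v^\perp}$. By \eqref{eq:size} we may apply the induction hypothesis to this matrix, with $K^2$ in place of $K$. As $\la F|_{v^\perp},q\ra=\la F,q\ra$, this gives
\[
|f^\sharp(p)-\la F,q\ra|\le e^{-K^2}.
\]
Let $h$ be the element provided by Lemma \ref{lem:lift}. Since $\deg(h-q)\le3N$, Lemma \ref{lem:fock}(2) gives
\[
|\la F,h-q\ra|\le\eps\|T_{3N}F\|\le\eps N^{2d}\sup_{B(0,L)}F^\sharp\le\tfrac12\sup_{B(p,L)}f^\sharp. \qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:graph}]
We have $n\ge N^{cd^3/3}$, and the constant in Lemma \ref{lem:count} does not depend on $c$. We may therefore fix the absolute constant $c$ so that
\[
(J+3)N^3\le\sqrt n/2 .
\]
Let $f=(P-P_n)\xi$. Then $\|f\|\le1$, $f\perp\Gamma_A(n)$, and
\begin{equation}\label{eq:f0}
\|f\|^2=\la f,\xi\ra\le|f(0)| .
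\end{equation}

We first show that the inner product in Lemma \ref{lem:mean} is negligible when $|p|\le\sqrt n/2$. For $h$ as in that lemma, write $W_{-p}h=(Ag,g)$. Here $g$ is the image under $W_{-p}$ of a polynomial of degree at most $2N$ and norm at most $2$. Parts (1) and (2) of Lemma \ref{lem:fock} give
\[
\|g_j\|\le2^{N+2}(j+1)^{d/2}e^{-j/16}\qquad(j>n).
\]
The terms $(Ag_j,g_j)$ with $j\le n$ are orthogonal to $f$. Hence, by Lemma \ref{lem:fock}(3),
\[
|\la W_pf,h\ra|\le\sum_{j>n}2j^K\|g_j\|\le e^{-K^2}.
\]
It follows that
\begin{equation}\label{eq:sub}
f^\sharp(p)\le\tfrac12\sup_{B(p,L)}f^\sharp+2e^{-K^2}\qquad(p\text{ good},\ |p|\le\sqrt n/2).
\end{equation}

Next we find a shell on which $f$ is very small. By Lemma \ref{lem:count}, the real numbers within distance $K^2L$ of the modulus of some bad point are covered by $J$ intervals of length at most $N^3$. So there is $\rho\in[N^3,(J+2)N^3]$ such that every $p$ with $||p|-\rho|\le K^2L$ is good. Starting from $f^\sharp\le1$ and applying \eqref{eq:sub} $K^2$ times, we get
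\[
f^\sharp(p)\le5\cdot2^{-K^2}\qquad\text{whenever }||p|-\rho|\le L .
\]

This produces a gap in the Taylor series of $f$. Let $l=\lceil\rho^2\rceil$, so that $l\le n$. Lemma \ref{lem:fock}(2) gives
\[
\|(T_l-T_{l-K})f\|\le10K(l+1)^{d/2}2^{-K^2}\le l^K2^{-K^2}.
\]
Norm convergence implies pointwise convergence, so $f=(A\varphi,\varphi)$ for an entire function $\varphi$. Put $h_0=(AT_l\varphi,T_l\varphi)\in\Gamma_A(n)$. Since $\deg A\le K$,
\[
h_0-T_lf=\big((1-T_l)A(T_l-T_{l-K})\varphi,\,0\big).
\]
By Lemma \ref{lem:fock}(3) and \eqref{eq:large}, this has norm at most $l^{2K}2^{-K^2}\le e^{-K^2/2}$. But $f\perp h_0$, so
\[
|f(0)|^2\le\|T_lf\|^2=\la f,T_lf-h_0\ra\le e^{-K^2/2}.
\]
Now \eqref{eq:f0} gives $\|f\|\le e^{-K^2/8}\le e^{-K}$.
\end{proof}

The matrix in Proposition \ref{prop:graph} is allowed to have exponentially large entries. We exploit this by approximating a general submodule by a very steep graph. Let $\cK_M(z,w)$ denote the matrix valued reproducing kernel of the closure of $M$ in $\cF\otimes\bC^r$.

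\begin{theorem}\label{thm:loss_EN}
Suppose that $M$ has division with loss $K$, where $K\ge K_d$. Then
\begin{equation}\label{eq:kernel}
\|\cK_M(z,w)\|e^{-(|z|^2+|w|^2)/2}\le\exp\big(-|z-w|^{1/a_d}\big)\quad\text{if }|z-w|\ge K^{2a_d},
\end{equation}
and $\kappa(M)\le K^{13da_d}$.
\end{theorem}

\begin{proof}
Let $P$ be the projection onto $\ol M$, let $\xi\in\bC^r$ be a unit vector, and let $A$ be as in Definition \ref{def:loss}. Fix an integer $b\ge K^3$, and put $k=(2b)^{a_d}$ and $n=2k$. Then $n^K\le e^{b/10}$.

The matrix $A'=e^bA$ has size at most $2b$. Let $(h,h')$ be the projection of the constant $(\xi,0)$ onto $\Gamma_{A'}(k)$. Then $h\in M$, $\deg h\le n$ and $\|h\|,\|h'\|\le1$.

Given $f\in M$ with $\|f\|\le1$, choose $g$ as in Definition \ref{def:loss}, and let $F=(Ag,e^{-b}g)\in\Gamma_{A'}$. By Lemma \ref{lem:fock}(3), $\|F\|\le2n^{2K}$. Proposition \ref{prop:graph} therefore gives
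\[
|\la F,(\xi,0)-(h,h')\ra|\le2n^{2K}e^{-2b}.
\]
Since $T_n(Ag)=T_nf$, the inner product on the left equals $\la f,\xi-h\ra-e^{-b}\la g,h'\ra$. Hence
\[
|\la f,\xi-h\ra|\le2n^{2K}e^{-2b}+n^Ke^{-b}\le e^{-b/2}.
\]
As $f$ was arbitrary, $\|P\xi-h\|\le e^{-b/2}$. By Lemma \ref{lem:fock}(1),
\[
(P\xi)^\sharp(z)\le2e^{-b/2}\qquad\text{if }|z|^2\ge4n .
\]
For $|z|\ge K^{2a_d}$ we may take $b=\lfloor|z|^{2/a_d}/4\rfloor$, which yields $(P\xi)^\sharp(z)\le\exp(-|z|^{1/a_d})$. This is \eqref{eq:kernel} for $w=0$. The general case follows by applying it to $M^w$ and conjugating by $W_w$.

Extend $P$ to the orthogonal projection of $L^2(\gamma)\otimes\bC^r$ onto $\ol M$. For $f\in M$,
\[
(\ol z_jf-P\ol z_jf)(z)=\int(\ol z_j-\ol w_j)\,\cK_M(z,w)f(w)\,d\gamma(w).
\]
Put $\ell=K^{2a_d}$. The left side of \eqref{eq:kernel} is always at most $1$, and it is at most $|z-w|^{-2d-3}$ when $|z-w|\ge\ell$. Young's convolution inequality now gives $\|\ol z_jf-P\ol z_jf\|\le2\ell^{2d+1}\|f\|$. The projection of $\ol z_jf$ onto $\cF\otimes\bC^r$ is $\partial_jf$, so the same bound holds for $\dist(\partial_jf,M)$. Thus $\kappa(M)\le4d\ell^{4d+2}\le K^{13da_d}$.
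\end{proof}

\section{Division with loss for all submodules of $\bC[z]^r$}

To apply Theorem \ref{thm:loss_EN} we need a value of $K$ that depends only on degrees. We first divide on very small polydiscs, where the module is close to a monomial one, and then glue the local divisions.

Let $M\ne0$ be generated by polynomials of degree at most $m$, where $m\ge1$. Put $\sS=\bC[z_0,\ldots,z_d]$. Let $H\subseteq\sS^r$ be the graded submodule generated by the homogenizations in degree $m$ of the generators. We recover $M$ from $H$ by setting $z_0=1$. The basis vectors of every free module have degree $0$.

\begin{lemma}\label{lem:gotzmann}
There is an integer $G$ with $m\le G\le(2mr)^{(2d)^{O(d)}}$ and the following property. If $J\subseteq\sS^r$ is a graded submodule with $\dim J_G=\dim H_G$, then $\dim J_n\ge\dim H_n$ for all $n\ge G$.
\end{lemma}

\begin{proof}
Put $s_n=\binom{n+d}{d}$ and $h(n)=\dim(\sS^r/H)_n$. We use three known facts.
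\begin{enumerate}
\item The regularity of $\sS^r/H$ is at most $(2mr)^{2^{O(d)}}$ \cite{CFN}. Hence $h$ agrees with its Hilbert polynomial for $n\ge n_0$, where $n_0\le(2mr)^{2^{O(d)}}$.
\item If a graded quotient of $\sS^r$ has dimension $qs_n+x$ in degree $n\ge1$, with $0\le x<s_n$, then its dimension in degree $n+1$ is at most $qs_{n+1}+x^{\la n\ra}$ \cite{Hul}. Here $x^{\la n\ra}=\sum_i\binom{k_i+1}{i+1}$ when $x=\sum_i\binom{k_i}{i}$ is the $n$th Macaulay expansion of $x$.
\item The Hilbert polynomial has a Gotzmann representation (see \cite{Del})
\[
qs_n+x(n),\qquad x(n)=\sum_{i=1}^{\sigma}\binom{n+b_i-i+1}{b_i},
\]
where $0\le q\le r$ and $d>b_1\ge\cdots\ge b_\sigma\ge0$.
\end{enumerate}
For $n\ge\max(\sigma,1)$ the sum in (3) is the $n$th Macaulay expansion of $x(n)$. Hence $x(n)<s_n$ and $x(n)^{\la n\ra}=x(n+1)$. Take $G=\max(m,n_0,\sigma)$. If $n\ge G$ and $\dim J_n\ge\dim H_n$, apply (2) to the submodule generated by a subspace of $J_n$ of dimension $\dim H_n$. This gives $\dim J_{n+1}\ge\dim H_{n+1}$.

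It remains to bound $\sigma$. We have $|x(n)|\le rs_n$ for $n\ge n_0$. By interpolation, the coefficients of $x$ are bounded by some $\beta$ with $d!+d\le\beta\le(2r(n_0+d))^{O(d)}$. Let $\sigma_j$ be the number of indices $i$ with $b_i\ge j$, so that $\sigma_d=0$. The terms with $b_i=j$ contribute $(\sigma_j-\sigma_{j+1})/j!$ to the coefficient of $n^j$. Each term with $b_i>j$ contributes at most $(\sigma_{j+1}+d)^d$ in absolute value. Thus $\sigma_j+\beta\le(\sigma_{j+1}+\beta)^{O(d)}$, and $\sigma=\sigma_0\le\beta^{(2d)^{O(d)}}$.
\end{proof}

Fix this $G$. Given radii $\varrho_1,\ldots,\varrho_d>0$, put $\varrho_0=1$ and
\[
\Big\|\sum f_{\alpha,i}z^\alpha e_i\Big\|_\varrho=\sum|f_{\alpha,i}|\varrho^\alpha .
\]
The vectors $\varrho^{-\alpha}z^\alpha e_i$ are called \emph{unit monomials}. Multiplication by $\varrho^{-\alpha}z^\alpha$ is an isometry for this norm.

A graded submodule $Z\subseteq\sS^s$ is \emph{$\eps$-monomial} if there are a set $\Lambda$ of unit monomials of degree $G$ and a basis $(q_\lambda)_{\lambda\in\Lambda}$ of $Z_G$ such that
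\begin{itemize}
\item $\|q_\lambda-\lambda\|_\varrho\le\eps$ for all $\lambda\in\Lambda$;
\item the module $J$ generated by $\Lambda$ satisfies $\dim J_n\ge\dim Z_n$ for all $n\ge G$.
\end{itemize}
The second part of the next lemma is a version with estimates of Schreyer's construction of syzygies.

\begin{lemma}\label{lem:monomial}
Let $Z$ be $\eps$-monomial with $\eps\le1/2$. Enumerate $\Lambda$, and let $Q$ be the matrix with columns $q_\lambda$.
\begin{enumerate}
\item Every $f\in Z_n$, $n\ge G$, can be written as $f=Qg$ with $g$ homogeneous and $\|g\|_\varrho\le2\|f\|_\varrho$.
\item Suppose that $|\Lambda|\le\sigma$ and $\eps\le\theta^{\sigma+1}$, where $0<\theta\le1/10$. Let $D=\operatorname{diag}(\theta^{-1},\theta^{-2},\ldots)$. Then $D\ker Q$ is $5\theta$-monomial.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $Q_0$ be the matrix with columns $\lambda$, so that $\|(Q-Q_0)g\|_\varrho\le\eps\|g\|_\varrho$. Call a unit monomial $\varrho^{-\alpha}z^\alpha e_\lambda$ of $\sS^\Lambda$ \emph{redundant} if $z^\alpha\lambda$ is divisible by an earlier element of $\Lambda$. Let $\mathcal C$ be the span of the non-redundant monomials. Then $Q_0$ maps $\mathcal C_{n-G}$ isometrically onto $J_n$. Hence $\|Qg\|_\varrho\ge\|g\|_\varrho/2$ for $g\in\mathcal C_{n-G}$. Since $\dim J_n\ge\dim Z_n$, the map $Q:\mathcal C_{n-G}\to Z_n$ is bijective. This proves (1).

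The redundant monomials span a submodule $J'$ that is generated in degrees at most $G$. By the bijectivity just proved, $\dim(\ker Q)_n=\dim J'_n$ for all $n$. Let $\nu$ be a redundant unit monomial of degree $G$, lying in the $i$th coordinate. There is a non-redundant unit monomial $\nu'$, in an earlier coordinate, with $Q_0\nu'=Q_0\nu$. Then $\|Q\nu-Q\nu'\|_\varrho\le2\eps$, so by (1) we have $Q\nu-Q\nu'=Qx$ with $\|x\|_\varrho\le4\eps$. The vector $\theta^iD(\nu-\nu'-x)$ belongs to $D\ker Q$, and its distance from $\nu$ is at most $\theta+4\eps\theta^{-\sigma}\le5\theta$. As $5\theta<1$, these vectors are linearly independent. By counting, they form a basis of $(D\ker Q)_G$. This proves (2).
\end{proof}

We now choose weights for which one Pl\"ucker coordinate dominates. This is an archimedean analogue of passing to an initial module over a valued field \cite{CM}.

\begin{lemma}\label{lem:weights}
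Let $0<\eps\le1/2$, $W=r(G+1)^d$ and $\tau=\log(W/\eps)$. There are radii $\varrho_1,\ldots,\varrho_d\le1/2$ and a diagonal matrix $D$ such that $DH$ is $\eps$-monomial, and all the $\varrho_j$ and $D_{ii}$ lie in $[e^{-O(\tau W^3)},1]$.
\end{lemma}

\begin{proof}
The integer weights
\[
w(z^\alpha e_i)=(i-1)(G+1)^d+\sum_{j=1}^d\alpha_j(G+1)^{j-1}
\]
are distinct on the monomials of degree $G$ and lie in $[0,W)$. Let $p_\Lambda$ be the Pl\"ucker coordinates of $H_G$ in the monomial basis, and let $w(\Lambda)$ be the sum of the weights in $\Lambda$. The function
\[
\phi(t)=\max_\Lambda\big(\log|p_\Lambda|-t\,w(\Lambda)\big)
\]
is convex and piecewise affine, with integer slopes in $[-W^2,0]$. It has at most $W^2$ corners. Hence it is affine on $[t-\tau,t+\tau]$ for some $t$ with $1\le t\le O(\tau W^2)$.

Let $\Lambda$ attain the maximum at $t$. It then attains the maximum on the whole interval. If $w(\Lambda')\ne w(\Lambda)$, comparison at one of the two endpoints gives
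\begin{equation}\label{eq:dominant}
|p_{\Lambda'}|e^{-tw(\Lambda')}\le e^{-\tau}|p_\Lambda|e^{-tw(\Lambda)} .
\end{equation}
Put $\varrho_j=e^{-t(G+1)^{j-1}}$ and $D_{ii}=e^{-t(i-1)(G+1)^d}$. The Pl\"ucker coordinates of $DH_G$ in the basis of unit monomials are the numbers $p_{\Lambda'}e^{-tw(\Lambda')}$. Take the basis of $DH_G$ whose $\Lambda$-block is the identity. By Cramer's rule, each remaining coefficient is, up to sign, a ratio of two Pl\"ucker coordinates whose index sets differ by a single exchange. By \eqref{eq:dominant} it has modulus at most $e^{-\tau}$. Each basis vector is thus within $We^{-\tau}=\eps$ of its unit monomial. The condition on dimensions follows from Lemma \ref{lem:gotzmann}.
\end{proof}

Give $(\sS^s)_G$ the inner product for which the monomials $z^\alpha e_i$ are orthonormal. Put $Z^0=H$. For $0\le l\le2d$, let $A_l$ be a matrix whose columns form an orthonormal basis of $Z^l_G$, and put $Z^{l+1}=\ker A_l$. (Some of these matrices may be empty.) Each $A_l$ has at most
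\[
\sigma=r(G+1)^{d(2d+1)}
\]
rows and columns. We also write $A_l$ for the matrix obtained by setting $z_0=1$, and then $\|A_l(z)\|\le(1+|z|)^G$. Let $\cZ^l$ be the analytic sheaf on $\bC^d$ generated by the columns of $A_l$. Write $\Delta(p,\delta)$ for the polydisc with centre $p$ and radius $\delta$.

\begin{lemma}\label{lem:local}
For $l<2d$, the sheaf $\cZ^{l+1}$ is the kernel of $A_l$. Moreover, there is $B\le(2rG)^{O(d^3)}$ with the following property. If $l\le2d$, $p\in\bC^d$, $0<\delta\le1$ and $f$ is a bounded section of $\cZ^l$ on $\Delta(p,\delta)$, then $f=A_lg$ on $\Delta(p,\delta e^{-B})$, with $g$ holomorphic and
\[
\sup|g|\le\Big(\frac{2+|p|}{\delta}\Big)^B\sup|f| .
\]
\end{lemma}

\begin{proof}
Put $Y=(2+|p|)/\delta$. Call an injective linear map \emph{tame} if its singular values and their reciprocals are at most $Y^{(2rG)^{O(d^3)}}$. Call a basis tame if its coordinate map is.

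The substitution $(z_0,z)\mapsto(z_0,z_0p+\delta z)$ preserves Hilbert functions and is tame in degree $G$. After making it, we may work on the unit polydisc. The columns of $A_l$ are now a tame basis of $Z^l_G$, and Lemmas \ref{lem:gotzmann} and \ref{lem:weights} still apply to $Z^0$.

Let $\eps_l=10^{-(2\sigma+2)^{2d-l}}$. Apply Lemma \ref{lem:weights} with $\eps=\eps_0$. The resulting radii satisfy $\log(1/\varrho_j)\le(2rG)^{O(d^3)}$, so in degree $G$ the norm $\|\cdot\|_\varrho$ is equivalent to the Euclidean norm up to a tame factor.

We claim that for each $l\le 2d$ there is a tame constant matrix $D_l$ such that $D_lZ^l$ is $\eps_l$-monomial. For $l=0$ this is Lemma \ref{lem:weights}. Suppose that it holds for $l$, with basis matrix $Q_l$. The columns of $D_lA_l$ and of $Q_l$ are two tame bases of $D_lZ^l_G$. Hence
\[
D_lA_l=Q_lC_l
\]
for a tame constant matrix $C_l$, and $\ker Q_l=C_lZ^{l+1}$. If $l<2d$, apply Lemma \ref{lem:monomial}(2) with $\theta=\eps_{l+1}^2$. Since $\theta^{\sigma+1}=\eps_l$ and $5\theta\le\eps_{l+1}$, we can take $D_{l+1}=DC_l$. Each of the $2d$ steps multiplies the bounds by one fixed tame factor, so the claim holds.

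By Lemma \ref{lem:monomial}(1), every $f\in Z^l_n$ with $n\ge G$ equals $A_lg$, where
\begin{equation}\label{eq:l1}
\|g\|_\varrho\le Y^{(2rG)^{O(d^3)}}\|f\|_\varrho
\end{equation}
uniformly in $n$. Setting $z_0=1$ preserves $\|\cdot\|_\varrho$ on homogeneous elements. So \eqref{eq:l1} holds for every $f$ in the dehomogenization of $Z^l$. In particular, the columns of $A_{l+1}$ generate the polynomial syzygies of $A_l$. The first assertion follows, because the analytic local rings are flat over $\bC[z]$.

Finally, let $f$ be a bounded section of $\cZ^l$ on the unit polydisc. As $\varrho_j\le1/2$, we have $\|f\|_\varrho\le2^d\sigma\sup|f|$. By Cartan's Theorem B, $f=A_lg_0$ for some holomorphic $g_0$. Truncating $g_0$ shows that $f$ is the sum of a series of polynomials in the module whose $\|\cdot\|_\varrho$-norms add up to at most $2\|f\|_\varrho$. Apply \eqref{eq:l1} to each term, and note that $\|g\|_\varrho$ dominates $|g|$ on the polydisc with radii $\varrho$.
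\end{proof}

The local divisions are glued by Cartan's induction on the dimension of a box.

\begin{theorem}\label{thm:division}
Every submodule of $\bC[z]^r$ generated in degrees at most $m$ has division with loss $K$ for some $K\le(2mr)^{(2d)^{O(d)}}$.
\end{theorem}

\begin{proof}
Translation preserves degrees, so it suffices to work at the origin. Let $x_1,\ldots,x_{2d}$ be the real coordinates on $\bC^d$, and fix $\rho\ge1$. A \emph{$j$-box} is a set $\Pi=[-\rho,\rho]^j\times\{y\}$ with $y\in[-\rho,\rho]^{2d-j}$. Let $\Pi^\delta$ be its open $\delta$-neighbourhood for the maximum norm. We prove the following by induction on $j$, with $B_0\le(2rG)^{O(d^3)}$ and $B_{j+1}=B_j^3$.

\smallskip
$(*_j)$ \emph{Let $\Pi$ be a $j$-box, $l\le2d-j$, $0<\delta\le1$ and $X=(2+\rho)/\delta$. Every section $f$ of $\cZ^l$ on $\Pi^\delta$ with $f^\sharp\le1$ can be written as $f=A_lg$ on $\Pi^{\delta e^{-B_j}}$, with $g$ holomorphic and $g^\sharp\le X^{B_j}$.}

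\smallskip
For $\Pi=\{p\}$, the function $f(z)e^{-\la z,p\ra+|p|^2/2}$ has modulus $f^\sharp(z)e^{|z-p|^2/2}$. So $(*_0)$ follows from Lemma \ref{lem:local}. We take $B_0\ge100$ so large that also $\|A_l(z)\|\le X^{B_0}$ on all the sets involved.

Assume $(*_j)$, and let $\Pi$ be a $(j+1)$-box and $l\le2d-j-1$. Write $x=x_{j+1}$, and let $\zeta$ be the complex coordinate of which $x$ is the real or imaginary part. Put $\delta_1=\delta e^{-B_j}$ and $\delta_2=\delta_1e^{-B_j}/2$. Choose equally spaced points $-\rho=t_0<\cdots<t_b=\rho$ with spacing between $\delta_1/4$ and $\delta_1/2$, and let $\Pi_i=\Pi\cap\{x=t_i\}$.

By $(*_j)$ we have $f=A_lg_i$ on $\Pi_i^{\delta_1}$, with $g_i^\sharp\le X^{B_j}$. For $i\ge1$ the difference $g_i-g_{i-1}$ is a section of $\cZ^{l+1}$ on $\Pi_i^{\delta_1/2}$. By $(*_j)$ again,
\[
g_i-g_{i-1}=A_{l+1}c_i\ \text{ on }\Pi_i^{\delta_2},\qquad c_i^\sharp\le2X^{B_j}(2Xe^{B_j})^{B_j}.
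\]
Let $\chi_i(x)$ increase smoothly from $0$ to $1$ across the interval $|x-t_i|\le\delta_2/2$, with $|\chi_i'|\le2/\delta_2$. Define $\tilde g$ on $\Pi^{\delta_2}$ to be $g_{i-1}+\chi_iA_{l+1}c_i$ where $|x-t_i|<\delta_2$, and extend it by the appropriate $g_i$ outside these zones. Then $\tilde g$ is smooth, $A_l\tilde g=f$, and $\tilde g$ is holomorphic in the variables $z'$ other than $\zeta$. Furthermore
\[
\partial\tilde g/\partial\ol\zeta=A_{l+1}\psi,\qquad\psi=\sum_ic_i\,\partial\chi_i/\partial\ol\zeta .
\]
Integrating over the $\zeta$-rectangle of $\Pi^{\delta_2}$, put
\[
\varphi(\zeta,z')=\frac1\pi\int\frac{e^{(\zeta-\omega)\ol\omega}}{\zeta-\omega}\,\psi(\omega,z')\,dA(\omega).
\]
Then $\partial\varphi/\partial\ol\zeta=\psi$, and $\varphi$ is holomorphic in $z'$. Since
\[
|e^{(\zeta-\omega)\ol\omega}|\,e^{-|\zeta|^2/2}=e^{-|\zeta-\omega|^2/2}e^{-|\omega|^2/2},
\]
we have $\varphi^\sharp\le3\sup\psi^\sharp$. The function $g=\tilde g-A_{l+1}\varphi$ is holomorphic on $\Pi^{\delta_2}$ and satisfies $A_lg=f$. The bounds above give $g^\sharp\le X^{B_j^3}$, and $\delta_2\ge\delta e^{-B_j^3}$. This proves $(*_{j+1})$.

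The columns of $A_0$ generate $M$. Given $f\in M$ and $n\ge1$, apply $(*_{2d})$ with $l=0$, $\delta=1$ and $\rho=\sqrt n$. We get $f=A_0g$ near the closed ball of radius $\sqrt n$, with $g^\sharp\le(2+\sqrt n)^{B_{2d}}\|f\|$. Then $T_n(A_0T_ng)=T_nf$. By Lemma \ref{lem:fock}(2), $\|T_ng\|\le n^K\|f\|$ for $n\ge K$, where $K=2B_{2d}=2B_0^{9^d}$ and we take $B_0$ to be an integer exceeding $\sigma$. The matrix $A_0$ has size at most $K$. The bound on $G$ in Lemma \ref{lem:gotzmann} completes the proof.
\end{proof}

Division with loss $K$ implies division with any larger loss, and $K_d\le(2d)^{O(d)}$. Theorems \ref{thm:loss_EN} and \ref{thm:division}, together with Lemma \ref{lem:reduction}, therefore give the main result.

\begin{theorem}\label{thm:main}
There is an absolute constant $C$ such that the following holds with $e_d=(2d)^{Cd}$. Let $M\subseteq\bC[z]^r$ be generated by polynomials of degree at most $m$, where $m\ge1$.
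\begin{enumerate}
\item $\kappa(M)\le(2mr)^{e_d}$.
\item If $|z-w|\ge(2mr)^{e_d}$, then
\[
\|\cK_M(z,w)\|e^{-(|z|^2+|w|^2)/2}\le\exp\big(-|z-w|^{1/e_d}\big).
\]
\item If $M$ is homogeneous, then in $\cH_d^{(t)}\otimes\bC^r$, for all $t\ge-d$ and all $i,j,n$,
\[
\big\|[S_i^*,S_j]|_{\cQ_n}\big\|\le\frac{(2mr)^{e_d}}{n+1}.
\]
\end{enumerate}
\end{theorem}

If the support of $\bC[z]^r/M$ has dimension $\delta$, then $\dim\cQ_n$ grows at most like $n^{\delta-1}$. Part (3) thus contains the Arveson--Douglas conjecture.

Bombieri's inequality \cite{BBEM} says that $\|g\|^2\|q\|^2\le\binom nk\|gq\|^2$ in $H^2_d$, for homogeneous $q$ of degree $k$ and $g$ of degree $n-k$. For an explicit $k$, the same constant works for division in any homogeneous submodule.

\begin{corollary}\label{cor:bombieri}
Let $M\subseteq\bC[z]^r$ be homogeneous and generated in degrees at most $m$, and let $k\ge(2mr)^{e_d}$ be an integer. Let $f\in M_n$ with $n>k$. The following hold in the norm of $H^2_d\otimes\bC^r$.
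\begin{enumerate}
\item $f=\sum_jz_jh_j$ with $h_j\in M_{n-1}$ and $\sum_j\|h_j\|^2\le\frac{n}{n-k}\|f\|^2$.
\item If $(q_i)$ is an orthonormal basis of $M_k$, then $f=\sum_ig_iq_i$ with $\sum_i\|g_i\|^2\le\binom nk\|f\|^2$.
\end{enumerate}
\end{corollary}

\begin{proof}
In the Fock norm $\sum_j\|\partial_jf\|^2=n\|f\|^2$ on $M_n$. By Theorem \ref{thm:main}(1), $\sum_j\|P_{M_{n-1}}\partial_jf\|^2\ge(n-k)\|f\|^2$. Hence the row $(z_1,\ldots,z_d):M_{n-1}^d\to M_n$ has a right inverse of squared norm at most $1/(n-k)$. Changing to the norm of $H^2_d$ gives (1).

Iterating (1), we write $f=\sum_wz_wh_w$, where $w$ runs over words of length $n-k$, $h_w\in M_k$ and $\sum_w\|h_w\|^2\le\binom nk\|f\|^2$. Put $g_i=\sum_w\la h_w,q_i\ra z_w$. The $d$-shift is a row contraction, so $\|g_i\|^2\le\sum_w|\la h_w,q_i\ra|^2$. This gives (2).
\end{proof}

We turn to lower bounds. They rest on the following observation. Suppose that a homogeneous module $J$ has a minimal generator of degree $n$, and let $f\in J_n$ be a unit vector orthogonal to $\sum_jz_jJ_{n-1}$. Then $\partial_jf\perp J_{n-1}$ for all $j$, so $\sum_j\dist(\partial_jf,J_{n-1})^2=n$. By continuity, if $M^{(s)}$ are homogeneous modules whose parts of degrees $n-1$ and $n$ converge to those of $J$ in the respective Grassmannians, then
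\begin{equation}\label{eq:semi}
\liminf_s\kappa(M^{(s)})\ge n .
\end{equation}

\begin{proposition}\label{prop:lower}
For every nonzero proper homogeneous ideal $I$,
\[
\sup_{g\in GL_d(\bC)}\kappa(gI)\ge\reg I .
\]
Consequently there is an absolute $c_0>0$ such that, for all large $d$ and all $m\ge2$, some homogeneous ideal generated in degrees at most $m$ has $\kappa\ge m^{2^{c_0d}}$.
\end{proposition}

\begin{proof}
By Bayer and Stillman \cite{BS87}, the generic initial ideal of $I$ for the reverse lexicographic order has a minimal generator of degree $\reg I$. In any finite set of degrees, this initial ideal is a limit of ideals $gI$. The first assertion follows from \eqref{eq:semi}.

The examples of Mayr and Meyer \cite{MM}, in the forms given by Bayer and Stillman \cite{BS88} and, for quadrics, by Koh \cite{Koh}, provide homogeneous ideals generated in degrees at most $m$ with regularity at least $m^{2^{c_1d}}$. Here $c_1>0$ is absolute and $d$ is large. Take $c_0<c_1$.
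\end{proof}

By the second part of Lemma \ref{lem:reduction}, a lower bound of the same form holds for the constant in Theorem \ref{thm:main}(3).

\begin{example}\label{ex:rank}
For $s>0$ let $M^{(s)}\subseteq\bC[x,y]^r$ be generated by the linear elements $xe_r$ and $xe_i-sye_{i+1}$, $i<r$. It has codimension $r$ in every degree, and it contains $x^{r-i+1}e_i$ for all $i$. The module $J$ generated by these monomials and by $ye_2,\ldots,ye_r$ also has codimension $r$ in every degree. Hence $M^{(s)}\to J$ in each degree as $s\to\infty$. Since $x^re_1$ is a minimal generator of $J$, \eqref{eq:semi} gives $\liminf\kappa(M^{(s)})\ge r$. So even for $d=2$ and $m=1$ there is no bound independent of the multiplicity.
\end{example}

Two questions remain open. First, the optimal exponent $e_d$ lies between $2^{c_0d}$ and $(2d)^{Cd}$, and we do not know its exact order. Second, let $G_0$ be the largest degree of a minimal generator of a lexicographic ideal. Every ideal with the same Hilbert function is generated in degrees at most $G_0$, so the supremum of $\kappa$ over these ideals lies between $G_0$ and $(2G_0)^{e_d}$. We do not know whether it equals $G_0$.

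\section{Appendix}

Here we prove the three elementary lemmas used above.

\begin{lemma}\label{lem:fock}
\begin{enumerate}
\item If $\deg f\le n$, then $f^\sharp(z)\le2^{n/2}e^{-|z|^2/4}\|f\|$.
\item If $f$ is holomorphic near the closed ball of radius $\sqrt n$, then
\[
\|f_n\|\le2(n+1)^{d/2}\sup_{|z|=\sqrt n}f^\sharp,\qquad\|T_nf\|\le2(n+1)^{(d+1)/2}\sup_{|z|\le\sqrt n}f^\sharp .
\]
\item If $A$ has size at most $K$, $n\ge K\ge100d$ and $\deg g\le n$, then $\|Ag\|\le n^K\|g\|$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) We have $|f(z)|^2\le\|f\|^2\sum_{j\le n}|z|^{2j}/j!\le2^ne^{|z|^2/2}\|f\|^2$.

(2) The number $\|f_n\|^2$ equals $n!\binom{n+d-1}{d-1}$ times the mean of $|f_n|^2$ over the unit sphere. For $n\ge1$, by orthogonality, that mean is at most $n^{-n}e^n\sup_{|z|=\sqrt n}(f^\sharp)^2$. Now use $n!\,n^{-n}e^n\le e\sqrt n$ and $\binom{n+d-1}{d-1}\le(n+1)^{d-1}$. The case $n=0$ is trivial, and the second estimate follows by summation.

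(3) Homogeneous parts are orthogonal for radial weights, and for $i\le K$
\[
\int|z|^{2i}|g_j|^2d\gamma=(j+d)\cdots(j+d+i-1)\|g_j\|^2\le(n+d+K)^i\|g_j\|^2 .
\]
Hence
\[
\|Ag\|^2\le(2e^2)^K\int(1+|z|^2)^K|g|^2d\gamma\le(6e^2n)^K\|g\|^2\le n^{2K}\|g\|^2.\qedhere
\]
\end{proof}

The next lemma is the classical principle that a holomorphic disc of small area has small diameter. We need constants that do not depend on the dimension of the target.

\begin{lemma}\label{lem:area}
Let $E(t)$ be a holomorphic family of subspaces of a finite dimensional Hilbert space, defined near the disc $|t|\le R$, with a nowhere vanishing holomorphic Pl\"ucker vector $\Psi(t)$. If
\[
\int_{|t|<R}\partial_t\ol\partial_t\log|\Psi|^2\,dA\le\mu,
\]
then $\|P_{E(t)}-P_{E(0)}\|\le10\sqrt\mu$ for $|t|\le R/2$.
\end{lemma}

\begin{proof}
We may assume that $R=1$ and $\mu\le1/100$. By the Riesz decomposition, $\log|\Psi|^2$ is the sum of a harmonic function and a Green potential $V\le0$, and $\int|V|\,dA\le\mu$. Multiplying $\Psi$ by a zero-free holomorphic function, we may assume that $|\Psi|^2=e^V\le1$.

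There is $t_0$ with $|t_0|\le1/2$ and $V(t_0)\ge-2\mu$. The harmonic function $1-\operatorname{Re}\la\Psi(t),\Psi(t_0)\ra/|\Psi(t_0)|$ is nonnegative, and its value at $t_0$ is at most $\mu$. By Harnack's inequality it is at most $9\mu$ for $|t|\le1/2$. So the angle between the lines spanned by $\Psi(t)$ and $\Psi(t_0)$ has cosine at least $1-9\mu$. This cosine is the product of the cosines of the principal angles between $E(t)$ and $E(t_0)$. Hence $\|P_{E(t)}-P_{E(t_0)}\|\le\sqrt{18\mu}$, and the triangle inequality finishes the proof.
\end{proof}

The last lemma is the standard bound on the Monge--Amp\`ere mass of a function of logarithmic growth.

\begin{lemma}\label{lem:MA}
If $U$ is smooth and plurisubharmonic on $\bC^d$ and $U\le D\log(1+|z|)+\mathrm{const}$, then $\int\det\Hess U\,dV\le(2(D+1))^d$.
\end{lemma}

\begin{proof}
Let $V=\frac{D+1}2\log(1+|z|^2)$. Then $\int\det\Hess V\,dV=(\pi(D+1)/2)^d/d!$. Given a ball, choose a constant $a$ such that $U+a>V+1$ on it. A regularized maximum of $U+a$ and $V$ is smooth and plurisubharmonic. It equals $U+a$ on the ball and $V$ outside a compact set, so by Stokes' theorem it has the same total mass as $V$. This bounds the mass of $U$ on every ball.
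\end{proof}

\end{document}
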